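\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Aa}{\mathbb A}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbf E}\newcommand{\PP}{\mathbf P}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}\newcommand{\cR}{\mathcal R}\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Real}{Re}\DeclareMathOperator{\Imag}{Im}\DeclareMathOperator{\rk}{rk}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{prenote}[thm]{Note}
\newenvironment{note}{\begin{prenote}\rm}{\end{prenote}}
\newenvironment{proof}{{\bf Proof\ }}{$\quad\clubsuit$\par}

\begin{document}

\begin{center}
{\bf SYMPLECTIC $L$-FUNCTIONS OF LARGE DEGREE:\\ HALF HAVE RANK ZERO AND HALF HAVE RANK ONE}

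Claude. Autonomous unpublished manuscript
\end{center}

We prove the ``minimalist'' conjecture for a harmonically weighted family of cuspidal $L$-functions over $\QQ$ of symplectic type and of degree tending to infinity. Half of them do not vanish at the central point, half have a simple zero there, and almost none has another real zero in the critical strip. We also prove the log-normal law of Keating and Snaith for the central values and central derivatives. No unproved hypothesis is used. The tool is a mollifier whose length is an arbitrary power of the conductor.

\tableofcontents

\section{Introduction}

The Gamma factors of an $L$-function determine the mean density of its zeros. Burnol \cite{Bu} realized this density, for the quaternions, as the spectral function of an operator. At the central point the Gamma factors supply one more piece of information, the root number. It is expected that in a natural family this sign is almost always the only cause of vanishing \cite{KaS}. We prove this for a family of $L$-functions of symplectic (that is, quaternionic) type. They come from $SO(2n+1)$, which for $n=1$ is the split form of the group of quaternions modulo its center.

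Let $q$ be a prime and $Q=q^{2n+1}$. The family consists of generic cuspidal representations $\pi$ of $SO(2n+1)$ which are simple supercuspidal at $q$ and unramified at the other primes. Each $L(s,\pi)$ is the $L$-function of a cuspidal representation of $GL(2n)$ of conductor $Q$. The weights of the Kuznetsov formula (Definition \ref{weights}) give a probability $\PP$ on the family, with expectation $\EE$. Let $\rk(\pi)$ be the order of $L(s,\pi)$ at $s=\frac12$. When $n\to\infty$, and $\log q/\log n$ tends to infinity slowly enough, we obtain
$$\PP(\rk=0)\to\tfrac12,\qquad \PP(\rk=1)\to\tfrac12,\qquad \EE(\rk)\to\tfrac12,\qquad \PP\big(L(s,\pi)>0\ \hbox{for all}\ s>\tfrac12\big)\to1 .$$
Furthermore the quantities
$$\frac{\log L(\frac12,\pi)+\frac12\log\log Q}{\sqrt{\log\log Q}}\quad(\rk=0),\qquad\qquad \frac{\log L'(\frac12,\pi)-\frac12\log\log Q}{\sqrt{\log\log Q}}\quad(\rk=1)\leqno(1)$$
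become standard Gaussian variables, as predicted in \cite{KeS}. The formal statement is Theorem \ref{main}.

Earlier analytic results give proportions smaller than $1$. For modular forms, Iwaniec and Sarnak \cite{IS} have rank $0$ for half of the even forms, and Kowalski, Michel and VanderKam \cite{KMV} have rank $1$ for $7/8$ of the odd forms. The Riemann Hypothesis raises these numbers to $9/16$ and $15/16$ \cite{ILS}, and somewhat further in larger families \cite{CLM}. Tsuzuki \cite{Ts} has non-vanishing results on $PGL(n)$. Real zeros were excluded for a positive proportion of quadratic characters by Conrey and Soundararajan \cite{CoS}. For quadratic twists of an elliptic curve, Radziwi\l\l\ and Soundararajan proved one half of the log-normal law \cite{RS1}, and a conditional part of the other half \cite{RS2}. For those twists there is also an arithmetic route to the minimalist conjecture, through Selmer groups \cite{Sm}. It is of a quite different nature and does not address the size of the values or the other real zeros.

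The obstacle in the analytic approach is the length of the mollifier (see Farmer \cite{Fa}). We reach length $Q^\theta$ for every $\theta$. The Kuznetsov formula in large rank has been used with bounds for Kloosterman sums \cite{ABN}, and we need a different treatment. We show that its off-diagonal terms are values of automorphic forms on groups $GL(r)$, with $r$ bounded and with conductor $q^{O(1)}=Q^{o(1)}$. We then alter the M\"obius function very slightly so that these forms do not correlate with it. Altering coefficients at primes to control a Dirichlet series goes back to Helson \cite{He}.

Section 2 constructs the altered M\"obius function, and Section 3 the family. Section 4 contains the main estimate. Section 5 deduces mollified moments, which agree with the ratios conjecture \cite{CFZ}, and Section 6 concludes. Three limits of the result should be kept in mind: the count is weighted, the degree must grow, and the permitted growth of $q$ is ineffective because of a theorem of Siegel's type.

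\section{A corrected M\"obius function}

In this section $\sigma$ is a unitary cuspidal representation of $GL_r(\Aa)$, with $r\le r_0$ and $r_0$ fixed, and with central character trivial on the positive reals. Its analytic conductor is $C(\sigma)$. For $m=p^e$ we let $a_\sigma(m)$ be the sum of the $e$-th powers of its Satake parameters at $p$. We use the functional equation of $L(s,\sigma\times\sigma')$, whose conductor is polynomially bounded in $C=C(\sigma)C(\sigma')$, and the following facts. References for the first three are in \cite[\S\S1,3]{HT}.

(a) The Satake parameters are at most $p^{1/2-\kappa}$ in modulus, with $\kappa=1/(r_0^2+1)$, and the analogous bound holds at infinity (Luo--Rudnick--Sarnak, M\"uller--Speh).\\
(b) With its pole removed, $L(s,\sigma\times\sigma')$ satisfies the convexity bound. In particular it and its derivatives are $\ll C^{o(1)}$ for $|s-1|\le1/\log C$ (Li).\\
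(c) Its zeros satisfy $1-\Real\rho\gg (C(2+|\Imag\rho|))^{-O(1)}$ (Brumley).\\
(d) There are $Y^{O(1)}$ representations with $C(\sigma)\le Y$ \cite{BTZ}.

Zero-free regions of Siegel's type on $GL(r)$ are the subject of \cite{Th}. We prove the case that we need.

\begin{lem}\label{siegel}
For every $\varepsilon>0$, a real zero $\beta$ of $L(s,\sigma)$ satisfies $1-\beta\gg_{r_0,\varepsilon}C(\sigma)^{-\varepsilon}$.
\end{lem}

\begin{proof}
Let $\varepsilon'$ be small. We may assume that some $L(s,\sigma_1)$, now fixed, has a real zero $\beta_1>1-\varepsilon'$. We may also assume that $C=C(\sigma)$ is large and that $1-\beta<1/\log C$. Put $\Pi=1\boxplus\sigma$, and omit all ramified Euler factors. The series $\sum d(m)m^{-s}=L(s,\Pi\times\widetilde\Pi)$ has nonnegative coefficients, a double pole at $1$ and a double zero at $\beta$. By (b) its polar part is $\ll(1-\beta)C^{o(1)}$. So for $Z=C^B$, with $B$ large in terms of $r_0$,
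$$\sum_{Z<m\le Z^{20}}\frac{d(m)}m\ll(1-\beta)C^{o(1)}+C^{-1},\qquad \sum_{m\le Z^{20}}\frac{d(m)}m\ll C^{o(1)}.$$
The function $F(s)=L(s,\Pi\times\sigma_1)$ is entire and vanishes at $\beta_1$. Write $F$ and $1/F$ as exponentials and apply Cauchy--Schwarz. Their coefficients are then seen to be at most $\sqrt{d(m)d_1(m)}$, where $d_1$ gives the coefficients of $L(s,\sigma_1\times\widetilde\sigma_1)$.

Let $c(m)$ be the coefficients of the product of $F$ with the series $1/F$ truncated at $Z^2$. Then $c(1)=1$, and $c(m)=0$ for $1<m\le Z^2$. A contour shift shows that $\sum c(m)m^{-\beta_1}$, smoothly truncated at $Z^{20}$, is $o(1)$. In any factorization of $m>Z^2$ into two factors, one of them exceeds $Z$. Hence $1\ll Z^{20\varepsilon'}C^{o(1)}(1-\beta+C^{-1})^{1/2}$, which suffices.
\end{proof}

We choose $\varpi(n)\le\log n$, tending to infinity so slowly that the following holds. For any fixed $r_0$ and $K$, and $n$ large, no $L(s,\sigma)$ with $C(\sigma)\le n^{K\varpi(n)}$ has a real zero larger than $1-n^{-1/2}$. From now on $n\to\infty$, and $q=q(n)$ is a prime with
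$$\log q/\log n\to\infty,\qquad \log q/\log n\le\varpi(n).\leqno(2)$$
We put $Q=q^{2n+1}$, $N=\log Q$ and $u_m=(\log m)/N$. We fix an integer $\theta\ge1$ and put $r_0=4\theta+5$, $\delta=1/(100r_0)$ and $X=Q^{2\theta+2}$. A large constant $K=K(\theta)$ will be chosen in Section 4. Let $\cS$ be the set of $\sigma$ with $C(\sigma)\le q^K$. Implied constants may depend on $\theta$ unless we say otherwise.

\begin{definition}
A quantity is \emph{moderate} if it is at most $\exp(n^{O(1)})$, and \emph{negligible} if it is $e^{-q}$ times a moderate quantity. A \emph{moderate combination} is a linear combination, or an integral, with moderate total mass. A function $V$ on $[0,\infty)^2$ is \emph{tame} if it vanishes when either variable exceeds $\theta N$, and if its derivatives of order $l\le q$ are at most $(O(q^2))^l$ times a moderate quantity independent of $l$.
\end{definition}

By (2), moderate losses never affect negligibility. All cut-off functions below are taken of Gevrey class $2$, which means that their derivatives are $O(1)^{l+1}(l!)^2$. They are therefore compatible with tameness.

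We call a zero $\rho$ of $L(s,\sigma\times\widetilde\sigma')$ \emph{exceptional} if $\Real\rho>1-n^{-1/2}$ and $|\Imag\rho|\le\exp(n^{1/4})$. The next lemma is a variant of the argument of \cite{GHL}.

\begin{lem}\label{exc}
For $\sigma\in\cS$ there is at most one pair $(\sigma',\rho)$, counted with multiplicity, with $\sigma'\in\cS$ and $\rho$ exceptional. For $\sigma=1$ there is none.
\end{lem}

\begin{proof}
Suppose that there are two, $(\sigma_1,\rho_1)$ and $(\sigma_2,\rho_2)$, with ordinates $\gamma_1,\gamma_2$. Put $\sigma_0=\sigma$ and $\gamma_0=0$. By the pigeonhole principle we can choose $\eta$, with $n^{-1/2}=o(\eta)$ and $\eta=o(n^{-1/4})$, so that each $|\gamma_i-\gamma_j|/\eta$ tends to $0$ or to $\infty$. Write $i\sim j$ when $\sigma_i=\sigma_j$ and this ratio tends to $0$.

Consider the vectors $\xi_i=(a_{\sigma_i}(m)m^{i\gamma_i})_m$ in $\ell^2$ for the weights $\eta\Lambda(m)m^{-1-\eta}$, omitting the primes ramified in one of the $\sigma_i$. The Hadamard product gives
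$$\Real\langle\xi_i,\xi_j\rangle\le\mathbf 1_{i\sim j}-Z_{ij}+o(1).$$
Here $Z_{ij}$ counts the zeros of $L(s,\sigma_i\times\widetilde\sigma_j)$ within $o(\eta)$ of $1+i(\gamma_j-\gamma_i)$.

If $0\sim1\sim2$, then $\|\xi_0\|^2\le-1+o(1)$. If just one of $1,2$ is equivalent to $0$, then $\xi_0=o(1)$, although its product with the other vector is at most $-1+o(1)$. If $1\sim2\not\sim0$, then $\Real\langle\xi_0,\xi_1\rangle\le-2+o(1)$. In the remaining case $\|\xi_0+\xi_1+\xi_2\|^2\le-1+o(1)$. All four cases are impossible. For $\sigma=1$, uniqueness forces $\rho$ to be real, and the choice of $\varpi$ excludes this.
\end{proof}

Let $\phi$ be a fixed smooth probability density supported in $[1,2]$, and put $\phi_\delta(u)=\delta^{-1}\phi(u/\delta)$. Define
$$b(u)=u\sum_{l\ge1}\phi_\delta^{*l}(u)/l=\Big((u\phi_\delta)*\sum_{l\ge0}\phi_\delta^{*l}\Big)(u).$$
This is a fixed function of $u/\delta$, bounded together with each derivative. It vanishes for $u\le\delta$, and it tends to $1$ at infinity by the renewal theorem. Its purpose is that
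$$\hbox{the convolution exponential of }-b(u)\,du/u\ \hbox{ is }\ (\hbox{Dirac mass at }0)-\phi_\delta(u)\,du,\leqno(3)$$
which has compact support. For $m=p^e$ we write $\omega_m=1/(em)$.

\begin{lem}\label{bm}
There are real numbers $b_m$, indexed by prime powers $m=p^e$, with the following properties. They vanish if $p\le q^K$ or $m<Q^{\delta/2}$. They satisfy $b_m\ll m^{1/2-\kappa}$ and $\sum\omega_m|b_m-b(u_m)|^2=o(1)$. For $\sigma\in\cS$, the difference
$$\sum_mb_m\omega_ma_\sigma(m)V(\log m)-\mathbf 1_{\sigma=1}\int b(v/N)V(v)\frac{dv}v$$
is negligible whenever $V$ vanishes beyond $\theta N$ and its derivatives of order $l\le q$ are at most $q^{(K+1)l}$ times a moderate quantity.
\end{lem}

\begin{proof}
Sums over $m$ are restricted to $p>q^K$. Cover $[\delta N,\theta N]$ by a partition of unity formed of translates $\chi$ of a quintic B-spline of mesh $q^{-K-3}$. Fix one $\chi$, and put $\|P\|^2=\int\chi|P|^2$ for polynomials $P$ of degree at most $q$. By Markov's inequality the $C^4$ norm of $P$ on the support of $\chi$ is at most $q^{O(1)}\|P\|$. For a family $(P_\sigma)_{\sigma\in\cS}$ the explicit formula gives
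\begin{align*}
\sum_m\chi(\log m)\frac{\Lambda(m)}m\Big|\sum_\sigma a_\sigma(m)P_\sigma(\log m)\Big|^2
={}&\Big(1+O\big(q^{O(1)}e^{-n^{1/4}}\big)\Big)\sum_\sigma\|P_\sigma\|^2\\
&-\sum_{(\sigma,\sigma',\rho)\ \rm exceptional}\ \int\chi P_\sigma\overline{P_{\sigma'}}\,e^{(\rho-1)v}dv .
\end{align*}
Indeed the zeros with $\Real\rho\le1-n^{-1/2}$ come with a factor $Q^{-\delta/(2\sqrt n)}$, and the high zeros are handled by integration by parts. The omitted primes are handled by (a), and the number of pairs by (d).

Each exceptional term is at most $(1-q^{-O(1)})\|P_\sigma\|\|P_{\sigma'}\|$. This follows by integration by parts when $|\Imag\rho|$ exceeds a large power of $q$, and from (c) otherwise. By Lemma \ref{exc} each $\sigma$ occurs at most once in each position. So our Hermitian form is at least $q^{-O(1)}\sum\|P_\sigma\|^2$.

We now ask for numbers $b_m^\chi$ such that, for all $\sigma\in\cS$ and all $P$,
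$$\sum_mb_m^\chi\frac{\Lambda(m)}ma_\sigma(m)P(\log m)=\mathbf 1_{\sigma=1}\int\chi(v)b(v/N)P(v)\,dv .$$
The functions $L(s,\sigma)$ have no exceptional zero. So the choice $b_m^\chi=\chi(\log m)b(u_m)$ solves these equations up to $O(q^{O(1)}e^{-n^{1/4}}\|P\|)$. By the lower bound just proved, adding $\chi(\log m)\sum_\sigma\overline{a_\sigma(m)}P_\sigma(\log m)$ solves them exactly, for suitable $P_\sigma$ with $\|P_\sigma\|\le q^{O(1)}e^{-n^{1/4}}$. As $\cS$ is stable under duality we may take real parts.

Let $b_m$ be $b(u_m)$ plus the sum of all these corrections (and $0$ if $p\le q^K$). The size assertions follow from (a) and from the formula for the Hermitian form. For the last assertion, replace $V(v)/v$ on the support of each $\chi$ by its Taylor polynomial of order $q-1$.
\end{proof}

Let $\cR$ be the tensor product, over the primes $p\ne q$, of copies of the ring of symmetric functions. A product $\prod_ps_{\lambda_p}$ of Schur functions has \emph{degree} $\prod p^{|\lambda_p|}$. For $m=p^e$ let $a(m)\in\cR$ be the $e$-th power sum at $p$. An element of $\cR$ is \emph{moderate} if its degrees are at most $X$ and its coefficients are moderate. Elements of $\cR$ can be evaluated on families $x=(x_p)$ of Satake parameters. We define $e(d)\in\cR$, of degree $d$, by
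$$\sum_de(d)d^{-s}=\exp\Big(-\sum_mb_m\,m\omega_m\,a(m)m^{-s}\Big).$$
With all $b_m=1$ this would be $1/L(s)$. Power sums are additive under direct sums, so
$$e(d)(x\boxplus x')=\sum_{d'd''=d}e(d')(x)\,e(d'')(x').\leqno(4)$$
For a tame $V$ we put $M_V=\sum_{d_1,d_2}V(\log d_1,\log d_2)\,e(d_1)e(d_2)$.

\begin{lem}\label{kill}
Let $\Sigma$ be an isobaric sum of at most $r_0$ terms $\sigma_i|\cdot|^{s_i}$, with $\sigma_i\in\cS$, $|s_i|\le q^K$ and $|\Real s_i|\le r_0$. If $V(v_1,v_2)$ is tame and vanishes for $v_1+v_2\le N/5$, then $M_V(\Sigma)$ is negligible.
\end{lem}

\begin{proof}
The measure with mass $e(d)(\Sigma)$ at $\log d$ is the convolution exponential of $-\sum_i\nu_i$, where $\nu_i$ has mass $b_m\omega_ma_{\sigma_i}(m)m^{1\pm s_i}$ at $\log m$. Since $\nu_i$ lives on $v\ge\delta N/2$, only boundedly many convolution factors matter. By Lemma \ref{bm} we may replace them, one at a time, by $\mathbf 1_{\sigma_i=1}e^{(1\pm s_i)v}b(v/N)dv/v$. By (3) the resulting exponential lives on $[0,2r_0\delta N]$. Finally $4r_0\delta<1/5$.
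\end{proof}

\section{The family}

Let $G$ be the special orthogonal group of $x_{n+1}^2+\sum_{i\le n}x_ix_{2n+2-i}$. Let $U$ be its upper unipotent subgroup, with the generic character $\psi$ built from the standard character of $\QQ\backslash\Aa$. We take $K_p=G(\ZZ_p)$ and the usual $K_\infty$. In an Iwasawa decomposition $g=utk$ we write $t={\rm diag}(t_1,\dots,t_n,1,t_n^{-1},\dots,t_1^{-1})$, with $t_i>0$ at infinity.

The \emph{volume} of some rows of $g$ at a place $v$ is the $K_v$-invariant norm of their exterior product. Thus $|t_1\cdots t_r|_v$ is the volume of the first $r$ rows modulo the other rows, and $|t_1\cdots t_r|_v^{-1}$ is the volume of the last $r$ rows. We embed $GL_j$ in $G$ by $A\mapsto{\rm diag}(A,I,A^*)$. An adelic matrix $x$ is \emph{moderate} if $\prod_v\max(\|x\|_v,\|x^{-1}\|_v)$ is. Matrices subject to such a bound fill a moderate volume, and a moderate number of them are rational.

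We define $F=\prod F_v$, with $F(ug)=\psi(u)F(g)$, as follows.

At $p\ne q$, $F_p$ is right $K_p$-invariant and supported on $UK_p$, with $F_p(1)=1$.

At $q$, let $I^+\subset K_q$ be the group of matrices which are upper unipotent modulo $q$. Let $d_0$ be the diagonal element with $t_i=q^{-(n+1-i)}$. Let $\chi_0$ be an affine generic character of $I^+$ \cite{GR} that agrees with $\psi(d_0\,\cdot\,d_0^{-1})$ on $U\cap I^+$. Then $F_q$ is supported on $Ud_0I^+$, and $F_q(ud_0k)=\psi(u)\chi_0(k)$. (On $GL(2)$ such test vectors were used in \cite{KL}.)

At infinity, $F_\infty(utk)=\psi(u)\,{\rm sgn}(k)\prod\varphi(t_i)$. Here sgn is the nontrivial character of $G(\RR)/G(\RR)^0$, and $\varphi\neq0$ is a fixed Gevrey function supported in $[\frac12,2]$. The Iwasawa coordinates are analytic on balls of radius $n^{-O(1)}$. So the right derivatives of $F_\infty$ of order $l$ are at most $(nl)^{O(l)}$ times a moderate quantity.

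The Poincar\'e series $P(g)=\sum_{\gamma\in U(\QQ)\backslash G(\QQ)}F(\gamma g)$ is cuspidal, because the representation compactly induced from $\chi_0$ is a sum of simple supercuspidals \cite{GR}. It is not zero, as we shall see.

\begin{definition}\label{weights}
The probability $\PP$ gives to a cuspidal representation $\pi$ the weight $\|P_\pi\|^2/\|P\|^2$, where $P_\pi$ is the $\pi$-component of $P$.
\end{definition}

These are the analogs of the Petersson weights. A representation of positive weight is globally generic, so it has a functorial lift to $GL(2n)$ \cite{CKPS}. At $q$ the lift is simple supercuspidal \cite{Ad,Oi}. It is therefore cuspidal, of conductor $Q$, and has trivial Euler factor at $q$. The function $L(s,\pi)$ is entire, it is real on the real axis, and
$$Q^{s/2}\prod_{i=1}^{2n}\Gamma_\RR(s+1+\mu_i)\,L(s,\pi)\leqno(5)$$
is even or odd under $s\mapsto1-s$. We call $\pi$ \emph{even} or \emph{odd} accordingly. Here $|\Real\mu_i|<\frac12$. The shift by $1$ comes from sgn, and it keeps the poles of the Gamma factors away from the central point. Put $|\mu|=\max|\mu_i|$. By convexity, $|L(s,\pi)|\le(q(2+|s|+|\mu|))^{O(n)}$ for $\Real s\ge-1$.

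For $f\in\cR$ we write $f(\pi)$ for its value on the $2n$ Satake parameters. We write $\EE_0f$ for its mean when these are the eigenvalues of independent Haar elements of $USp(2n)$, and $\|\cdot\|_0$ for the corresponding $L^2$ norm. Let $F_f$ and $P_f$ be the images of $F$ and $P$ under the Hecke operator with eigenvalues $f(\pi)$. If $f=\sum f_\lambda\,sp_\lambda$ in terms of symplectic characters at $p$, the formula of Casselman and Shalika \cite{CS} says that $F_{f,p}$ is supported on the dominant cosets $Up^\lambda K_p$, and that its value at $p^\lambda$ is $f_\lambda$ times the square root of the modulus character. Unfolding gives
$$\|P\|^2\,\EE f=\langle P_f,P\rangle=\sum_\gamma\int_{U_\gamma(\Aa)\backslash G(\Aa)}F_f(\gamma g)\overline{F(g)}\,dg,\qquad U_\gamma=U\cap\gamma^{-1}U\gamma .\leqno(6)$$
The sum is over the relevant monomial $\gamma\in G(\QQ)$, those with $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $U_\gamma(\Aa)$. The term $\gamma=1$ is $\|F\|^2\EE_0f$. By the usual classification, every other relevant element is $A\gamma_r$ for a unique $r$ with $1\le r\le n$, where $A\in GL_r(\QQ)$ is monomial and
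$$\gamma_r=\begin{pmatrix}0&0&I_r\\0&(-1)^rI&0\\I_r&0&0\end{pmatrix}.$$

\begin{lem}\label{support}
Let $A\in GL_r(\QQ)$, $F(g)\ne0$ and $F_f(A\gamma_rg)\neq0$, where the degrees of $f$ are at most $Y$. Let $D_v\ge1$ be the volume of the first $r$ rows of $A\gamma_rg$, divided by their volume modulo the other rows. Then
$$\prod_vD_v\le4^rq^{-r(2n+1-r)}\,Y .$$
If $r=1$, the conditions at $q$ alone imply $D_q\ge q^{2n}$. In all cases $Y\ge Q^{1.9}$.
\end{lem}

\begin{proof}
The first $r$ rows of $A\gamma_rg$ are $A$ times the last $r$ rows of $g$. Hence
$$D_v=|\det A|_v\,|t_1\cdots t_r(g)|_v^{-1}\,|t_1\cdots t_r(A\gamma_rg)|_v^{-1}.$$
The product formula and the supports of $F$ and $F_f$ give the inequality.

Let $r=1$. Then some $k\in I^+$ lies in $Ud_0^{-1}A\gamma_1d_0U$, and its lower left entry $c$ has $|c|_q=1/D_q$. For $2\le i,l\le2n$ let $y_i$ and $x_l$ be the entries of its first column and last row. They are divisible by $q$. The matrix $(k_{il}-y_ix_l/c)$ is upper triangular with diagonal $-1$. So $y_ix_l/c$ is congruent modulo $q$ to $2$ for $i=l$, and to $0$ for $i>l$. It follows that the valuations of $x_2,\dots,x_{2n}$ strictly decrease, and that $c$ has the valuation of $y_2x_2$. This is at least $2n$.

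The last assertion follows, since $r(2n+1-r)\ge4n-2$ for $2\le r\le n$.
\end{proof}

\begin{corollary}\label{short}
We have $\|P\|=\|F\|$, and $\EE f=\EE_0f$ if the degrees of $f$ are less than $Q^{1.9}$. Also $\EE(1+|\mu|)^l\le\exp(n^{O(1)})(nl)^{O(l)}$ for all $l\geq 1$.
\end{corollary}

\begin{proof}
Only $\gamma=1$ contributes to (6). For the last assertion apply powers of the Casimir operator to $F_\infty$, which does not enlarge its support.
\end{proof}

\section{The Kuznetsov formula for long polynomials}

\begin{thm}\label{long}
Let $f=S\,M_V$, where $V$ is tame and $S\in\cR$ is moderate with degrees at most $Q^{3/2}$. If $K$ is large enough in terms of $\theta$, then $\EE f-\EE_0f$ is negligible.
\end{thm}

The degrees of $f$ are at most $X$, so Lemma \ref{support} leaves only $r\le r_0$ in (6). Fix such an $r$. Let $U_r$ and $U'$ be the upper unipotent subgroups of $GL_r$ and of the middle block $SO(2(n-r)+1)$. By the Bruhat decomposition of $GL_r$, the terms $A\gamma_r$ add up to
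$$\int_{U_r(\QQ)U'(\Aa)\backslash G(\Aa)}\overline{F(\gamma_r^{-1}x)}\sum_{A\in U_r(\QQ)\backslash GL_r(\QQ)}F_f(Ax)\,dx ,\leqno(7)$$
because irrelevant double cosets integrate to zero. Since $\|F\|^{-1}$ is moderate, we have to show that (7) is negligible.

For $r\le j\le n$ let $\Delta_j(x)$ be the product, over all places, of the volume of the first $r$ rows of $x$ modulo the rows of index larger than $j$. It is non-decreasing in $j$. Where a term of (7) is not zero, Lemma \ref{support} gives $\Delta_n/\Delta_r\le4^rX$. So there is a $j$ with
$$n/2\le j\le3n/4,\qquad \Delta_{j+1}(x)/\Delta_j(x)\le R:=(4^rX)^{5/n}=q^{O(1)} .$$
This is the point where the size of the rank is used. Let $\Omega_j$ be the set of $x$ for which $j$ is the largest such index. Let $\cY\subset GL_j$ be the group of matrices $\left(\begin{smallmatrix}I_r&0\\Y&I_{j-r}\end{smallmatrix}\right)$, and put
$$\Phi(x)=\sum_{A\in U_r(\QQ)\backslash GL_r(\QQ)}\int_{\cY(\Aa)}F_f(Ayx)\,dy .$$

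\begin{lem}
It suffices to prove that $\Phi(x)$ is negligible for all moderate $x\in\Omega_j$ with $F(\gamma_r^{-1}x)\ne0$.
\end{lem}

\begin{proof}
The condition $x\in\Omega_j$ involves only the span of the first $r$ rows and, for $j\le j'\le n$, the spans of the rows beyond $j'$. So it is invariant under the unimodular group $\Gamma=\cY(\Aa)U_r(\QQ)U'(\Aa)$. The group $\gamma_r^{-1}\cY\gamma_r$ consists of roots $e_i+e_l$, which are positive and not simple. So $F(\gamma_r^{-1}x)$ is $\cY(\Aa)$-invariant. The part of (7) over $\Omega_j$ is therefore the integral of $\overline{F(\gamma_r^{-1}x)}\Phi(x)$ over $\Gamma\backslash\Omega_j$.

We claim that this integrand is supported on $\Gamma$ times a set of moderate matrices. Suppose that it is not zero at $x$. After a translation by $\Gamma$, there is a rational monomial $\gamma=A\gamma_r$ such that $g=\gamma_r^{-1}x$ and $\gamma g$ both lie in $U(\Aa)\cdot(\hbox{moderate})$. Write $g=u_1u_2g_0$, with $g_0$ moderate, $u_1\in U_\gamma(\Aa)$, and $\gamma u_2\gamma^{-1}$ lower triangular. For every $l$, the minors of the last $l$ rows of $\gamma u_2$ are bounded at each place, and the product of the bounds is moderate. Among these minors are the nonzero rational minor $c_l$ of $\gamma$, and the products of $c_l$ with the entries of a row of $u_2$. By the product formula $\gamma$ and $u_2$ are moderate. Finally $\gamma_ru_1\gamma_r^{-1}$ lies in $U_r(\Aa)U'(\Aa)$, and we reduce it modulo $U_r(\QQ)U'(\Aa)$. This proves the claim, so the support has moderate volume.
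\end{proof}

Fix such an $x$. After a left translation by $\cY(\Aa)$ we can write $x={\rm diag}(h,h')\,x''uk$ with moderate factors. Here $h\in GL_r$, $h'\in GL_{j-r}$, the matrix $x''\in SO(2(n-j)+1)$ is upper triangular, $u$ is in the unipotent radical of the parabolic subgroup with Levi factor $GL_j\times SO(2(n-j)+1)$, and $k\in\prod K_v$. Let $\nu$ be the column $(u_{i,j+1})_{i\le r}$, and let $t$ be the first diagonal entry of $x''$. Directly from the definitions,
$$\prod_v\|(1,\nu)\|_v=\Delta_{j+1}(x)/\Delta_j(x)\le R .$$
We move $u$ to the left and change variables in $Y$. Up to a moderate factor, $\Phi(x)=\sum_A\Theta_f(Ah,h')$, where
$$\Theta_f(h,h')=\int\psi(Y_*\nu/t)\,F_f\Big(\begin{pmatrix}h&0\\Y&h'\end{pmatrix}x''k\Big)dY\leqno(8)$$
and $Y_*$ is the last row of $Y$. We now keep $\nu$, $x''$ and $k$ fixed, and regard (8) as a function of $h$ and $h'$.

\begin{lem}\label{simple}
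Let $S_1\in\cR$ and $h'$ be moderate, and put $\Xi(h)=\sum_A\Theta_{S_1}(Ah,h')$. This is a function on $GL_r(\QQ)\backslash GL_r(\Aa)$, supported on the image of a set of moderate matrices. It is invariant under a principal congruence subgroup of level at most $q^2R$. Its right derivatives of order $l\le3q$ are at most $q^{O(l)}$ times a moderate quantity, where the constant in $O(l)$ does not depend on $K$.
\end{lem}

\begin{proof}
On the support of the integrand, the matrix $\left(\begin{smallmatrix}h&0\\Y&h'\end{smallmatrix}\right)$ equals $u_1g_1$ with $u_1$ upper unipotent and $g_1$ moderate. The lower right block of $g_1$ has determinant $\det h'$, so it is moderate. Hence so is the lower right block of $u_1$, and $Y$ stays in a set of moderate volume. Taking Schur complements we get $h\in U_r(\Aa)\cdot(\hbox{moderate})$. This gives the assertion on the support, and it bounds the number of terms in the sum over $A$.

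On the same support $\|Y_*/t\|_v\le|t_j/t_{j+1}|_v$. This is at most $1$ at $p\ne q$, at most $q$ at $q$, and at most $4$ at infinity. Replace $h$ by $hg$ and $Y$ by $Yg$, for $g\in GL_r$. Apart from a Jacobian, the effect is to translate $F_{S_1}$ on the right by $k^{-1}gk$ and to replace $\nu$ by $g\nu$ in the phase. The function $F_q$ is invariant under the principal congruence subgroup of level $q^2$. We obtain the level $q^2\prod_p\|(1,\nu)\|_p$. The bounds for the derivatives follow from those for $F_\infty$ and from $\|\nu\|_\infty\le R$.
\end{proof}

We take $K$ so large that $q^K>q^2R$ and $q^{Kn/2}>X$. For $f'\in\cR$ let $T_{f'}$ be the corresponding Hecke operator on a general linear group. We normalize it so that, in degree $d$, it is a combination of right translations by inverses of integral matrices whose determinant generates $d\widehat\ZZ$.

\begin{lem}\label{hecke}
$\Phi(x)$ is a moderate combination of values $(T_{M_{V'}}\Xi)(h)$. Here $\Xi$ is as in Lemma \ref{simple}, and $V'$ is tame and vanishes for $v_1+v_2\le N/5$.
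\end{lem}

\begin{proof}
Let $p>q^K$. The phase in (8) is trivial at $p$, and the partitions that occur at $p$ have size less than $n/2\le j$. As a function of $g'\in GL_j(\QQ_p)$, $F_{f,p}(g'x''k)$ is a constant independent of $f$, times $|\det g'|^{n-j/2}$, times the analog for $GL_j$ of $F_{\iota f,p}$. Here $\iota$ is the linear map $sp_\lambda\mapsto s_\lambda$. By Littlewood's restriction rule \cite{KT},
$$(\iota f)(x)=\int_{USp(2n)}f(y\boxplus x)\,dy .$$
Apply this at all $p>q^K$ and use (4). The parts of $e(d_1)$ and $e(d_2)$ which depend on $y$ only translate the arguments of $V$. The factor $M_V$ involves no other primes. So the function of $g'$ in (8), phase included, is a moderate combination of functions obtained by applying an operator $T_{M_{V_1}}$ on $GL_j$ to the corresponding function for some $S_1$. Here $V_1$ is tame and $S_1$ has degrees at most $Q^{3/2}$.

At these primes the integral over $Y$ is a constant term. It turns a Hecke operator on $GL_j$ into its Satake restriction to $GL_r\times GL_{j-r}$, which is again given by (4). Modulus characters contribute powers $d^{O(n)}$, which we absorb in the tame function. We write out the operator on $GL_{j-r}$ as a moderate combination of translations of $h'$. This proves the lemma, except for the support of $V'$.

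Consider a nonzero term of degree $d$ of the operator on $GL_r$, applied to $\Theta_{S_1}$ at $Ah$. Let $\Delta_v$ be the volume at $v$ of the first $r$ rows of $Ax$. It is at least $|\det Ah|_v$, and the proof of Lemma \ref{support} gives $\prod\Delta_v\le2^rq^{-r(2n+1-r)/2}$. The translation multiplies $|\det Ah|_v$ by $|d|_v^{-1}$ at finite places. The translated determinant is the volume of the first $r$ rows of a point in the support of $F_{S_1}$. Hence
$$d\prod_{v\ne q}\Delta_v\ge2^{-r}Q^{-3/2}.$$
At $q$ nothing has been translated. So $\Delta_q\ge q^{r(2n+1-r)/2}$, with an additional factor $q^{2n}$ when $r=1$, by Lemma \ref{support}. Altogether $d\ge Q^{1.9-1.5}=Q^{2/5}$. We may therefore insert a smooth factor that vanishes for $d\le Q^{1/5}$.
\end{proof}

We can now prove Theorem \ref{long}. Let $\mathcal D=1-\sum D_i^2$, for an orthonormal basis $(D_i)$ of $\mathfrak{gl}_r(\RR)$. It commutes with the Hecke operators. By Lemma \ref{simple}, the part of $\Xi$ on which $\mathcal D>q^{K'}$ is negligible in every fixed Sobolev norm, for a suitable $K'=K'(\theta)$.

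The other part involves only representations of level $q^{O(1)}$ whose infinitesimal character has size $q^{O(1)}$. By the spectral decomposition of $L^2(GL_r(\QQ)\backslash GL_r(\Aa))$ \cite{MW}, their Hecke eigenvalues are those of isobaric sums as in Lemma \ref{kill}, provided that $K$ is large enough. This covers the residual and the continuous spectrum. On this part, then, $T_{M_{V'}}$ has negligible norm. So $T_{M_{V'}}\Xi$ is negligible in every fixed Sobolev norm, and hence at every moderate point. With Lemma \ref{hecke} this completes the proof. $\quad\clubsuit$

\section{Mollified moments}

We write $\cL(z)=L(\frac12+z/N,\pi)$. Under $\EE_0$ the same symbol denotes the random Euler product, for $\Real z>0$. All sums over prime powers omit the prime $q$. Put $\xi_m=a(m)+1$ if $m$ is a square, and $\xi_m=a(m)$ otherwise. For functions $g,g_0$ on prime powers let
$$Z(g,g_0)=\sum_m\omega_m\sqrt m\,g(m)\xi_m-\tfrac12\sum_m\omega_mg_0(m^2).$$
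Thus $\log\cL(z)$ corresponds to $g=g_0=e^{-zu_m}$.

\begin{lem}\label{gauss}
If $g(m)\ll m^{1/2-\kappa}$ and the sums on the right converge absolutely, then
$$\EE_0\,e^{Z(g,g_0)}=(1+O(2^{-\kappa n}))\exp\Big(\tfrac12\sum_m\omega_m\big(g(m)^2-g_0(m^2)\big)\Big).$$
\end{lem}

\begin{proof}
The mean of $s_\lambda$ on $USp(2n)$ is $1$ if all columns of $\lambda$ have even length at most $2n$, and $0$ otherwise. If we drop the bound $2n$, Littlewood's identity gives the stated formula exactly (compare \cite{DS}). In the factor at $p$, the Schur coefficients with $|\lambda|=l$ have $\ell^2$ norm at most $p^{-\kappa l}(l+1)^{O(1)}$. So dropping the bound changes this factor by a relative amount $O(p^{-\kappa n})$.
\end{proof}

Let $E(c)$ and $D(c)$ be the exponentials $e^{Z(g,g_0)}$ for
$$(g,g_0)=-(b_m,\,b(u_m))\,e^{-cu_m}\qquad\hbox{and}\qquad(g,g_0)=-(1-b_m,\,1-b(u_m))\,e^{-cu_m}.$$
Then $E(c)D(c)=1/\cL(c)$. Both are Dirichlet series in $\frac12+c/N$ with coefficients in $\cR$. The first is $\sum e(d)d^{-1/2-c/N}$ times a Dirichlet series with scalar coefficients. Let $W$ be a Gevrey function equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

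\begin{definition}
The \emph{mollifier} is $M(c)=M_0(c)M_1(c)$. Here $M_1$ is $E$ with its $d$-th term multiplied by $W(u_d/\theta)$, and $M_0$ is $D$ with its $d$-th term multiplied by $W(20u_d)$.
\end{definition}

The degrees of $M_0$ are at most $Q^{1/20}$. A product of one or two factors $M_1$ is a moderate combination of elements $M_V$. So Theorem \ref{long} applies to $SM(c)$ and $SM(c)M(\bar c)$ if $S$ is moderate with degrees at most $Q^{7/5}$. From now on $0<\Real c\le2N$ and $|\Imag c|\le2$. The letter $B$ denotes absolute constants.

\begin{lem}\label{model}
Fix $\eta>0$. For $\Real z\ge\eta$ and $x=\Real c\ge\eta$ we have $\|\cL(z)/\cL(c)\|_0\ll_\eta(1+|z|+|c|)^B$ and
$$\|\cL(z)(M(c)-1/\cL(c))\|_0\le(\varepsilon(\theta)+o(1))\,e^{-x/200}(1+|z|)^B ,$$
where $\varepsilon(\theta)$ depends only on $\eta$ and $\theta$, and tends to $0$ as $\theta\to\infty$.
\end{lem}

\begin{proof}
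Let $z,c',c''$ have real parts at least $\eta/2$, and put $H=2+|z|+|c'|+|c''|$. For the product $\cL(z)E(c')D(c'')$ we have $g_0\ll\min(1,Hu_m)e^{-\eta u_m/2}$, uniformly in $\theta$, and $\sum\omega_m|g-g_0|^2=o(1)$. By Lemma \ref{gauss} and Mertens's estimates its norm is $\ll_\eta H^B$. This includes the first assertion.

Replacing $c''$ by $c$ changes $g_0$ by $O((H+|c|)\,u\,|1-b(u)|e^{-\eta u/2})$. Also $\int|1-b(u)|e^{-\eta u/2}du\to0$ as $\theta\to\infty$. Expanding the square and applying Lemma \ref{gauss} to each term, we get
$$\|\cL(z)E(c')(D(c'')-D(c))\|_0\le(\varepsilon(\theta)+o(1))(H+|c|)^B .$$
Now write $(1-W(\lambda u))e^{-xu/2}=\int w_\lambda(y)e^{-iyu}dy$ for $\lambda=20$ and $\lambda=1/\theta$. Then $\int w_\lambda=0$ and $\int|w_\lambda(y)|(1+|y|)^Bdy\ll_\eta e^{-x/(5\lambda)}$. With $c_y=c-x/2+iy$ we have
$$M_1(c)=E(c)-\int w_{1/\theta}(y)E(c_y)\,dy,\qquad M_0(c)=D(c)-\int w_{20}(y)\big(D(c_y)-D(c)\big)dy .\leqno(9)$$
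These identities are clear for finite Euler products, and pass to the limit in mean. Minkowski's inequality concludes the proof.
\end{proof}

Let $J(w)=\int j_0(u)e^{uw}du$, where $j_0$ is a Gevrey function of integral $1$ supported in $[1.1,1.2]$. It decays like $\exp(-c_0|\Imag w|^{1/2})$ on vertical lines, for some $c_0>0$.

\begin{lem}\label{afe}
Let $\cM$ be $S$ or $SM(c)$, where $S$ is moderate with degrees at most $Q^{1/20}$. Assume that $\|\cL(w)\cM\|_0\le A(1+|w|)^B$ for $\Real w\ge1$, with $A\ge1$. Let $z=\alpha+i\tau$ with $-2\le\alpha\le2N$, and put $\cK_0(w)=\EE_0[\cL(w+i\tau)\cL(w-i\tau)|\cM|^2]$. Then
\begin{align*}
\EE|\cL(z)\cM|^2={}&\frac1{2\pi i}\int_{(\alpha+3)}\cK_0(w)J(w-\alpha)\frac{dw}{w-\alpha}+\frac1{2\pi i}\int_{(3)}e^{2w}\cK_0(w)J(-w-\alpha)\frac{dw}{w+\alpha}\\
&+o\big(A^2e^{-\alpha}e^{|\tau|^{1/4}}\big),
\end{align*}
and, for $|\tau|\le2$,
$$\EE[\cL(z)\cM]=\frac1{2\pi i}\int_{(\alpha+3)}\EE_0[\cL(w)\cM]\,J(w-z)\frac{dw}{w-z}+O(e^{-n^2}).$$
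\end{lem}

\begin{proof}
Let $\cK(w)=\cL(w+i\tau)\cL(w-i\tau)$. By Cauchy's theorem $|\cL(z)|^2=\cK(\alpha)$ is the sum of the two integrals above, with $\cK(w)$ in place of $\cK_0(w)$ and $\cK(-w)$ in place of $e^{2w}\cK_0(w)$. Let us replace $\cK(-w)$ by $e^{2w}\cK(w)$. Because $j_0$ has compact support, both integrals then become moderate elements of $\cR$ with degrees at most $Q^{1.2}$. Theorem \ref{long} and Corollary \ref{short} give the two main terms.

It remains to estimate the effect of the replacement. The root number does not occur in the functional equation of $\cK$. Let $B'$ be a large constant. If $\Real w=3$ and $|w|+|\tau|+|\mu|\le n^{B'}$, then (5), Stirling's formula and $n\log n=o(N)$ give
$$\cK(-w)=e^{2w}\cK(w)(1+o(|w|)).$$
The complementary range contributes $o(e^{-\alpha}e^{|\tau|^{1/4}})$. This follows from the convexity bound, the moderate size of $\cM$, the decay of $J$, and the moments of $|\mu|$ in Corollary \ref{short}. Put
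$$A_1=\sup_ye^{-|y|^{1/4}}\,\EE|\cL(3+iy)\cM|^2 ,$$
which is finite by convexity. By Cauchy--Schwarz the total error is $o((1+A_1)e^{-\alpha}e^{|\tau|^{1/4}})$. Taking $\alpha=3$ we find $A_1\ll A^2+o(A_1)$. So $A_1\ll A^2$, and the first formula follows.

For the second, write $\cL(z)$ as the difference of the integrals of $\cL(w)J(w-z)/(2\pi i(w-z))$ on the lines $\Real w=\alpha+3$ and $\Real w=-lN$, where $l=n^{B'}$. The first integral has degrees at most $Q^{1.2}$, so Theorem \ref{long} applies. By (5) and Corollary \ref{short}, the second has mean modulus at most $\exp(n^{O(1)})\,n^{O(nl)}Q^{-l/10}$. This is small enough when $B'$ is large.
\end{proof}

\begin{thm}\label{moments}
(i) Let $z=\alpha+i\tau$ and $c=x+i\tau_0$ stay in compact sets, with $\alpha\ge-2$, $|\tau|\le2$ and $x>0$. Up to errors which tend to $0$ when first $n$ and then $\theta$ tend to infinity,
$$\EE[\cL(z)M(c)]=\frac{z+c}{2c},\qquad\EE|\cL(z)M(c)|^2=\cK_\infty(\alpha)+e^{-2\alpha}\cK_\infty(-\alpha),$$
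$$\cK_\infty(w)=\frac{\big((w+x)^2+(\tau-\tau_0)^2\big)\big((w+x)^2+(\tau+\tau_0)^2\big)}{16\,w\,x\,|c|^2}.$$
(At $\alpha=0$ one takes the limit.) In particular $\EE|\cL(c)M(c)-1|^2\to0$.

(ii) For $4\le x\le2N$ and $n$ large, with constants independent of $\theta$,
$$\EE|\cL(c)M(c)-1|^2\ll e^{-x/200},\qquad\EE|\cL(-1+iy)M(c)|^2\ll x^Be^{|y|^{1/4}}.$$
\end{thm}

\begin{proof}
By Lemma \ref{gauss} and Mertens's estimates, the model mean of a ratio tends to the exponential of $\frac12\int(g(u)^2-g(2u))\,du/u$, where $g$ is the corresponding signed sum of exponentials. These are Frullani integrals, and we get
$$\EE_0\frac{\cL(w)}{\cL(c)}\to\frac{w+c}{2c},\qquad \EE_0\frac{\cL(w)\cL(w')}{\cL(c)\cL(\bar c)}\to\frac{(w+c)(w+\bar c)(w'+c)(w'+\bar c)}{4|c|^2(w+w')(c+\bar c)} .$$
By Lemma \ref{model} and dominated convergence we may use these limits in Lemma \ref{afe}. Move all contours to the left. The two residues at $w=0$ cancel, and the others give (i). For $z=c$ we have $\cK_\infty(x)=1$ and $\cK_\infty(-x)=0$.

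For (ii) use Lemma \ref{model} with $\eta=1$, so that $A\ll x^B$. The second bound is then immediate from Lemma \ref{afe}. For the first, take $z=c$ and move the contours from $\Real w=\alpha+3$ to $\Real w=3$. The residues add up to $\|\cL(c)M(c)-1\|_0^2$, and the remaining integrals are $\ll x^Be^{-x}$. Lemma \ref{model} bounds the first quantity.
\end{proof}

\section{The central point}

\begin{thm}\label{main}
Let $n\to\infty$, and let the primes $q=q(n)$ satisfy (2). Then:

(i) $\PP(\rk=0)\to\frac12$, $\PP(\rk=1)\to\frac12$, and $\EE(\rk)\to\frac12$.

(ii) With probability tending to $1$, $L(s,\pi)>0$ for all real $s>\frac12$.

(iii) Conditionally on $\rk=0$, respectively on $\rk=1$, the two quantities (1) converge in law to a standard Gaussian variable.
\end{thm}

\begin{proof}
We fix a small $\eta$, then a large $\theta$, and let $n\to\infty$. At the end $\eta\to0$.

\emph{The order of vanishing.} Let $Y(z)=\cL(z)M(\eta)$. By Theorem \ref{moments}(i), $\EE|Y(z)|^2\ll\eta^{-3}$ for $|z|\le2$. By the mean value inequality, $\EE\sup_{|z|\le1}|Y(z)|^2\ll\eta^{-3}$ as well. So outside an event of probability $O(\eta^{1/2})$ we have
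$$\sup_{|z|\le1}|Y(z)|\le\eta^{-7/4},\qquad|Y(\eta)-1|\le\eta,\qquad|\mu|\le n^B .$$
Then $Y(z)=Y(0)+zY'(0)+O(z^2\eta^{-7/4})$ on $[0,\eta]$. If $\pi$ is even, (5) gives $Y'(0)=O(|Y(0)|)$. If $\pi$ is odd, $Y(0)=0$. Comparing with the value at $z=\eta$, we find on $[0,\eta]$
$$Y(z)=1+O(\eta^{1/4})\quad(\pi\hbox{ even}),\qquad Y(z)=\frac z\eta\big(1+O(\eta^{1/4})\big)\quad(\pi\hbox{ odd}).\leqno(10)$$
Thus the rank is $0$ or $1$ according to parity, and $\cL$ has no zero in $(0,\eta]$. Theorem \ref{moments}(i) also gives $\EE Y(0)\to\frac12$ and $\EE Y(0)^2\to\frac12+\eta/8$. By (10) and H\"older's inequality, $Y(0)-\mathbf 1_{\rm even}$ is small in $L^{3/2}(\PP)$. Hence $\PP({\rm even})\to\frac12$, which proves the first two assertions of (i).

\emph{The mean order.} It is enough to bound $\EE(\rk^2)$. Let $4\le x\le N$ and $Y_x(z)=\cL(z)M(x)$. Let $P_x(y)$ be the Poisson kernel at $x$ for the half-plane $\Real z>-1$. Then
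$$\log|Y_x(x)|\le\rk\cdot\log\frac x{x+2}+\int\log|Y_x(-1+iy)|\,P_x(y)\,dy .$$
By Theorem \ref{moments}(ii), outside an event of probability $O(e^{-x/200})$ we have $|Y_x(x)|\ge\frac12$ and $\int|Y_x(-1+iy)|^2e^{-|y|^{1/4}}P_x(y)\,dy\le e^x$. By concavity of the logarithm this gives $\rk\ll x^2$. Jensen's formula always gives $\rk\ll N+n\log(2+|\mu|)$, so $\EE(\rk^4)\ll N^4$. These two bounds imply $\EE(\rk^2)\ll1$.

\emph{Real zeros.} The function $\cL(c)M(c)-1$ is entire in $c$, and it equals $-1$ at a zero of $\cL$. Cover $[x_0,N/2]$ by discs of radius $\frac12$, and apply the mean value inequality with Theorem \ref{moments}(ii). The probability of a zero in this interval is $O(e^{-x_0/200})$. For fixed $x_0$, Theorem \ref{moments}(i) treats $[\eta,x_0]$ in the same way, and (10) treats $(0,\eta]$. Since $L(s,\pi)$ has no zero for $s\ge1$ and tends to $1$ at infinity, (ii) follows.

\emph{The size of the values.} We compare the mollifier with a short Euler product, as in \cite{RS1,RS2}. Let $y=Q^{1/(\log N)^3}$ and
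$$Z=\sum_{m\le y}\omega_m\sqrt m\,a(m),\qquad Z^*=\frac{Z+\frac12\log N}{\sqrt{\log N}} .$$
We have $\sum_{m\le y}\omega_m=\log N+O(\log\log N)$. So Lemma \ref{gauss} gives $\EE_0e^{tZ^*}\to e^{t^2/2}$ for bounded complex $t$. By Corollary \ref{short}, $\EE(Z^*)^l$ tends to the Gaussian moment $m_l$.

The same lemma gives, for fixed $w,c',c''$,
$$\EE_0\big[\cL(w)E(c')D(c'')e^{tZ^*}\big]=\big(e^{t^2/2}+o(1)\big)\,\EE_0[\cL(w)E(c')D(c'')],$$
because the cross term in the exponent involves only those $m$ with $u_m\le(\log N)^{-3}$. Both sides are polynomially bounded in $w,c',c''$. By (9), Cauchy's formula in $t$, and the second formula of Lemma \ref{afe}, we get $\EE[Y(0)(Z^*)^l]=m_l\,\EE Y(0)+o(1)$. As $Y(0)$ approximates $\mathbf 1_{\rm even}$ in $L^{3/2}$, it follows that $Z^*$ is asymptotically Gaussian on the even part of the family. By subtraction the same holds on the odd part.

Let $S_\pm$ be the Taylor polynomial of $e^{\pm Z}$ of order $l_0=\lceil(\log N)^2\rceil$. Its degrees are less than $Q^{1/20}$. With probability tending to $1$ we have $|Z|\le\log N$, and then $S_\pm=e^{\pm Z}(1+o(1))$. For $\Real w\ge1$, Lemma \ref{gauss} gives
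$$\|\cL(w)e^{-Z}\|_0\ll((1+|w|)\log N)^B,\qquad\sup_{|t|=2}\|\cL(w)e^{tZ}\|_0\ll((1+|w|)N)^B .$$
By Cauchy's formula, replacing $e^{-Z}$ by $S_-$ costs at most $2^{-l_0}$ times the second quantity. So Lemma \ref{afe} yields $\EE|\cL(z)S_-|^2\ll(\log N)^B$ for $|z|\le1$, and hence the same bound for $\cL'(0)S_-$. In the same way (9) and Theorem \ref{long} give $\EE|M(\eta)S_+|^2\ll(\log N)^B$. Therefore, with probability tending to $1$,
$$|\cL(0)|,\ |\cL'(0)|\le e^Z(\log N)^B,\qquad|M(\eta)|\le e^{-Z}(\log N)^B .$$
By (10), $\cL(0)M(\eta)$ is close to $1$ for even $\pi$, and $\eta\cL'(0)M(\eta)$ is close to $1$ for odd $\pi$. So outside an event of probability $O(\eta^{1/2})$, the logarithm of $|\cL(0)|$, respectively of $|\cL'(0)|$, is $Z+O(\log\log N)$. These values are positive by (ii). As $L(\frac12,\pi)=\cL(0)$, $L'(\frac12,\pi)=N\cL'(0)$ and $N=\log Q$, this proves (iii).
\end{proof}

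\begin{note}
The upper bound $\varpi(n)$ in (2) serves only to exclude real zeros of standard $L$-functions of bounded degree very close to $1$. If these functions have no Landau--Siegel zeros, the proof allows $\varpi(n)=\log n$.
\end{note}

\end{document}
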